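\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rst}{Result}
\renewcommand*{\therst}{\Alph{rst}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Aper}{\mathcal A^{\mathrm{per}}}

\title{A Boundary Harnack Principle for Elliptic Systems in Bumpy Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a boundary Harnack principle for elliptic systems. Suppose that the coefficients are $\varepsilon$-periodic and that the domain is close to a half-space at every scale above $\varepsilon$. Then there is a matrix solution $W$ such that, outside a layer of width $C\varepsilon$, $W$ is invertible and $W^{-1}u$ is H\"older continuous, uniformly in $\varepsilon$, for every solution $u$ vanishing on the boundary. The flatness need not improve from one scale to the next, so the boundary may be fractal and Lipschitz estimates may fail. We deduce a Liouville theorem and a factorization of Green's kernel. In an arbitrary bumpy half-space, we expand Poisson's kernel with a sharp remainder and characterize the boundary layers that converge far from the wall. This answers questions of Kenig and Prange.
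\end{abstract}

\section{Introduction}

Our subject is the behavior near a rough boundary of the solutions $u:\Omega\to\R^N$ of
\begin{equation}\label{sys}
\left\{\begin{array}{rll}
-\nabla\cdot A(x/\varepsilon)\nabla u&=0,&x\in\Omega\cap B(0,2),\\
u&=0,&x\in\partial\Omega\cap B(0,2).
\end{array}\right.
\end{equation}
The matrix $A$ is periodic, possibly constant. The boundary has no structure. It is arbitrary below the scale $\varepsilon$, and it may carry bumps of small slope at all larger scales.

Avellaneda and Lin \cite{AL} proved Lipschitz estimates for \eqref{sys}, uniform in $\varepsilon$, in smooth domains. Kenig and Prange obtained them above a bumpy graph $x_d=\varepsilon\psi(x'/\varepsilon)$ with $\psi$ bounded, first for $\psi\in C^{1,\nu}$ \cite{KP1}, then at large scales for Lipschitz $\psi$ \cite{KP2}. Zhuge \cite{Zhu} removed all microscopic regularity, and Higaki, Prange and Zhuge \cite{HPZ} treated fluids over bumpy John boundaries. In these works the deviation from flatness is summable over the scales. Without such a condition one still has $W^{1,p}$ estimates for finite $p$ \cite{BW}, but these do not say how solutions vanish.

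For one real equation, that question is settled by the boundary Harnack principle \cite{Anc,Dah,Wu,CFMS,JK}: the quotient of any solution by a positive one is H\"older continuous up to the boundary. This principle underlies scalar potential theory in rough domains. Its proofs use the maximum principle, which systems lack. We show that it nevertheless holds for systems, with a matrix in the denominator.

The estimates of \cite{KP1} were meant as a step towards the study of boundary layers
\begin{equation}\label{bl}
-\nabla\cdot A(x)\nabla v=0\quad\text{in }\Omega,\qquad v=g\quad\text{on }\partial\Omega,
\end{equation}
in a bumpy half-space. For a flat wall, Prange \cite{Pra} showed that $v$ tends to a constant by expanding Poisson's kernel; see \cite{KLS,AKMP} for smooth domains. For the Stokes system with constant coefficients, random and almost periodic walls were treated in \cite{BG,GM}. Two problems are left open in \cite[section 1 and end of section 7]{KP1}: to expand Poisson's kernel at a bumpy wall, and to understand the limit of $v$ when $\psi$, $A$ and $g$ all oscillate. We solve both. The expansion turns out to need no structure on the wall.

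\subsection{Framework}

Fix $d\geq2$, $N\geq1$, $\lambda,\nu_0\in(0,1)$, $M_0>0$ and a lattice $\Lambda_0\subset\R^d$. Constants may depend on these data and on the exponents named in each statement. The class $\cA$ consists of the real measurable $A=(A^{\alpha\beta}_{ij})$ such that
\[
A(x)\xi\cdot\xi\geq\lambda\max(|\xi|^2,|A(x)\xi|^2),\qquad\xi\in\R^{dN}.
\]
This form of ellipticity and boundedness is preserved by transposition and homogenization. No symmetry is assumed. We write $A\in\Aper$ if moreover $[A]_{C^{0,\nu_0}}\leq M_0$ and $A$ is periodic with respect to a rotated copy of $\Lambda_0$.

Let $\Omega$ be open, $D(x):=\operatorname{dist}(x,\partial\Omega)$, and let $L$ be the divergence form operator under consideration. Functions in $H^1_0(\Omega)$ are extended by zero. For an open set $U$, we write $u\in\cS(U)$ if $\zeta u\in H^1_0(\Omega)$ for all $\zeta\in C_c^\infty(U)$ and $Lu=0$ in $\Omega\cap U$. When $U$ is bounded we also require $u\in L^2(U)$. A matrix belongs to $\cS(U)$ if its columns do. Stars refer to the transposed operator.

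For $\delta\leq1/2$, we say that $\Omega$ is \emph{$\delta$-flat at $(z,r)$} if there is a unit vector $n=n_{z,r}$ with
\begin{equation}\label{flat}
B(z,r)\cap\{(x-z)\cdot n>\delta r\}\ \subset\ B(z,r)\cap\Omega\ \subset\ \{(x-z)\cdot n>-\delta r\}.
\end{equation}
A \emph{bumpy half-space} is any open set with $\{x_d>1\}\subset\Omega\subset\R^d_+$.

\subsection{Outline of the main results}

In the first two results, either $L=-\nabla\cdot A(x/\varepsilon)\nabla$ with $A\in\Aper$ and $\varepsilon>0$, or $A\in\cA$ is constant and $\varepsilon=0$.

\begin{rst}[boundary Harnack principle, section \ref{secbh}]\label{rA}
For $0<\alpha<1$ there exist $\delta,C>0$ with the following property. Let $0\in\partial\Omega$, and let $\Omega$ be $\delta$-flat at $(z,r)$ for all $z\in\partial\Omega\cap B(0,1)$ and $\varepsilon<r\leq4$. Put
\[
O:=\{x\in\Omega\cap B(0,1/4):\ D(x)>C\varepsilon\}.
\]
There is an $N\times N$ matrix $W\in\cS(B(0,2))$ such that
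\[
C^{-1}D(x)^{2-\alpha}|\xi|\leq|W(x)\xi|\leq CD(x)^\alpha|\xi|,\qquad x\in O,\ \xi\in\R^N,
\]
and every $u\in\cS(B(0,2))$ satisfies
\[
\|W^{-1}u\|_{C^{0,\alpha}(O)}\leq C\|u\|_{L^2(B(0,2))}.
\]
\end{rst}

For $\varepsilon=0$ this is an estimate up to the boundary of a Reifenberg flat domain. It applies for instance to the Lam\'e system in a snowflake.

\begin{rst}[Liouville theorem and Green's kernel, section \ref{secentire}]\label{rB}
For $0<\alpha<1$ there exist $\delta,C>0$ with the following property. Let $\partial\Omega\neq\emptyset$, and let $\Omega$ be $\delta$-flat at $(z,r)$ for all $z\in\partial\Omega$ and $r>\varepsilon$. There is an $N\times N$ matrix $W\in\cS(\R^d)$, invertible in $\Omega\cap\{D>C\varepsilon\}$, such that
\[
\Bigl\{u\in\cS(\R^d):\ \fint_{B(0,R)}|u|^2=O(R^{2+2\alpha})\text{ as }R\to\infty\Bigr\}=\{Wc:\ c\in\R^N\}.
\]
Let $x,y,p\in\Omega$ and $\rho:=|x-y|$. If $C\varepsilon<D(x),D(y)\leq\rho/C$, $|p-x|\leq\rho$ and $D(p)\geq\rho/4$, then Green's kernel factors as
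\begin{equation}\label{factor}
G(x,y)=W(x)W(p)^{-1}\,\Gamma\,\bigl(W^*(y)W^*(p)^{-1}\bigr)^T,\qquad|\Gamma|\leq C\rho^{2-d}.
\end{equation}
\end{rst}

Formula \eqref{factor} is a matrix counterpart of the upper bound of Bogdan \cite{Bog}.

In the next two results $\Omega$ is a bumpy half-space, $A\in\Aper$, and we scale so that $\varepsilon=1$. There are then unique $W\in\cS(\R^d)$ and $W^*\in\cS^*(\R^d)$ that stay at bounded mean square distance from $x_d^+I$ (Proposition \ref{propW}). Let $G^0$ be Green's kernel of the homogenized operator $-\nabla\cdot\overline A\nabla$ in $\R^d_+$. For $z\in\partial\R^d_+$ put $K(x,z):=\partial_{y_d}G^0(x,z)$, so that $P^0:=K\overline A^{dd}$ is the homogenized Poisson kernel.

\begin{rst}[expansion, section \ref{secexp}]\label{rC}
If $x_d\geq2$, $z\in\partial\R^d_+$ and $|x-z|\geq32$, then
\[
\bigl\|G(x,\cdot)-K(x,z)(W^*)^T\bigr\|_{H^1(B(z,4))}\leq C\,\frac{\log|x-z|}{|x-z|^d}.
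\]
The logarithm cannot be removed, even for the Laplacian above a smooth graph.
\end{rst}

For the graphs of \cite{KP1} this is a pointwise expansion of Poisson's kernel; see \eqref{poisson}.

Let $\|g\|_{ul}:=\sup_x\|g\|_{H^1(B(x,1))}$. A solution of \eqref{bl} is a function $v=g+u$ on $\Omega$ with $Lv=0$, $\|u\|_{ul}<\infty$, and $\zeta u\in H^1_0(\Omega)$ for all $\zeta\in C_c^\infty(\R^d)$. It has the \emph{tail} $V\in\R^N$ if $v(x)\to V$ as $x_d\to\infty$ in every cone $|x'|\leq\kappa x_d$.

\begin{rst}[boundary layers, section \ref{secbl}]\label{rD}
If $\|g\|_{ul}<\infty$, then \eqref{bl} has a unique solution. With the bounded function $\bar g$ defined in \eqref{gbar},
\begin{equation}\label{blexp}
\Bigl|v(x)-\int_{\partial\R^d_+}P^0(x,z)\bar g(z)\,dz\Bigr|\leq C\,\frac{\log x_d}{x_d}\,\|g\|_{ul},\qquad x_d\geq32.
\end{equation}
The solution has the tail $V$ if and only if $\bar g(R\,\cdot)\to V$ weakly-$*$ in $L^\infty$ as $R\to\infty$.

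Suppose that $g$ has the periods of $A$, and that $\Omega=\{x_d>\psi(x')\}$ with $\psi\in C(\R^{d-1};[0,1])$. If $\psi$ is almost periodic in the sense of Bohr, the tail exists. If $\psi$ is a stationary random field, the tail exists almost surely, and it is deterministic when $\psi$ is weakly mixing.
\end{rst}

No Diophantine condition relates the lattice to the direction or to the frequencies of the wall.

\subsection{Comments and strategy of proof}

\begin{description}
\item[Lipschitz estimates] They can fail under the hypotheses of Result \ref{rA}, as in a wedge of opening slightly larger than $\pi$. The matrix $W$ accounts for the whole failure: \eqref{t4} gives the best Lipschitz constant between two scales, up to a fixed factor.
\item[matrix quotient] Two decoupled equations generally vanish at different rates at the tip of a wedge. Hence the condition number of $W$ need not be bounded, and the order of the factors in \eqref{factor} matters.
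\item[flatness] It cannot simply be dropped. In section \ref{seccounter} we give a system with constant coefficients for which the principle fails in a convex wedge. We do not compute the threshold $\delta$.
\item[closest results] Kozlov and Maz'ya \cite{KM1,KM2} found asymptotic formulas at a boundary point for equations of any order, when the coefficients have small oscillation or the boundary is a Lipschitz graph of small slope. Kozlov \cite{Koz} treated systems with coefficients of small oscillation. In their setting, these formulas contain an explicit form of the one-point Theorem \ref{theo} below. They do not cover fractal boundaries or rapidly oscillating coefficients.
\end{description}

\paragraph{Strategy of proof}
We replace the cone of positive solutions by the cone of solutions that are close to linear, \emph{relative to their own slope}, at a given scale. This cone is preserved when the scale decreases. It therefore contains an $N$-dimensional space of solutions at all scales, and this space defines $W$. Modulo this space, every solution decays almost quadratically. The errors made at different scales are never added up, so no Dini condition appears.

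Invariant cones are a classical tool in hyperbolic dynamics. The renormalization of $W$ by a matrix at each scale parallels the transformation theorem of Cheeger and Naber \cite{CN,CJN}. The division into improvement and iteration lemmas comes from \cite{AL}, the use of approximation at each scale from \cite{AS}, and the comparison with exact solutions rather than polynomials from \cite{AL,KP1,GNO}.

\subsection{Overview of the paper}

Section \ref{secprel} collects known estimates and proves an approximation lemma. Results \ref{rA} to \ref{rD} are proved in sections \ref{secbh} to \ref{secbl}. Section \ref{secgen} extends the principle to the Stokes system, and to almost real equations in Lipschitz domains of any slope. It ends with the counterexample.

\subsection{Further notations}

Given \eqref{flat}, let $H_{z,r}:=\{(x-z)\cdot n>0\}$ and $\ell_{z,r}(x):=((x-z)\cdot n)^+$. We set
\[
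\|u\|_{z,r}^2:=c_d\,r^{-d-2}\int_{B(z,r)}|u|^2,
\]
with $c_d$ chosen so that $\|\ell_{z,r}\|_{z,r}=1$. The \emph{slope} and the \emph{excess} of $u$ are
\[
m_{z,r}(u):=c_d\,r^{-d-2}\int_{B(z,r)}\ell_{z,r}\,u\in\R^N,\qquad e_{z,r}(u):=\|u-\ell_{z,r}m_{z,r}(u)\|_{z,r}.
\]
Thus $\|u\|_{z,r}^2=|m_{z,r}(u)|^2+e_{z,r}(u)^2$. We omit $z$ when it is fixed.

\section{Preliminaries}\label{secprel}

\subsection{Classical estimates}

Caccioppoli's inequality holds in $\cS(U)$ on all balls of $U$, whatever $\Omega$ is. We write $\cS^0$ for the class $\cS$ of a constant matrix $\overline A\in\cA$ in the half-space $H_{z,r}$. These solutions are smooth up to the flat boundary \cite{ADN}. Hence, for $h\in\cS^0(B(z,r))$ and $a:=\partial_nh(z)$,
\begin{equation}\label{model}
|a|\leq C\|h\|_r,\qquad\|h-\ell_ra\|_s\leq C\,\frac sr\,\|h\|_r\quad(0<s\leq r).
\end{equation}

Suppose that $\Omega$ is $\delta$-flat at $(z,r)$ and at $(z',r')$, with $B(z',r')\subset B(z,r)$ and $t:=\delta r\leq r'/10$. Then
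\begin{equation}\label{tilt}
r'|n-n'|\leq16t,\qquad|\ell_{z,r}-\ell_{z',r'}|\leq19t\quad\text{in }B(z',r').
\end{equation}
Indeed, in the smaller ball $(x-z')\cdot n'>t$ implies $(x-z)\cdot n>-t$, and symmetrically. The points $z'\pm2tn'$ give $|(z'-z)\cdot n|\leq3t$. The point $z'+r'(n'-n)/(2|n'-n|)$ then gives the bound on $n-n'$.

\subsection{Homogenization and interior estimates}

Let $A\in\Aper$, with homogenized matrix $\overline A$ and correctors $\chi\in W^{1,\infty}$. There is a bounded periodic tensor $\Xi$ such that, for $\varphi\in H^2_{loc}$,
\begin{equation}\label{twoscale}
\nabla\cdot A\nabla(\varphi+\chi\nabla\varphi)=\nabla\cdot\overline A\nabla\varphi+\nabla\cdot(\Xi\nabla^2\varphi);
\end{equation}
see \cite[Proposition 2.2]{KLS}. If $-\nabla\cdot A(\cdot/\varepsilon)\nabla u=\nabla\cdot F$ in $B(x,t)$, then by \cite[Lemmas 9 and 16]{AL}, uniformly in $\varepsilon$,
\begin{equation}\label{AL}
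\|u\|_{L^\infty(B(x,t/2))}\leq C\Bigl(\fint_{B(x,t)}|u|^2\Bigr)^{1/2}+Ct\|F\|_{L^\infty(B(x,t))}.
\end{equation}
When $F=0$, the same bound holds for $t\|\nabla u\|_{L^\infty(B(x,t/2))}$.

\subsection{Green operators and flat pairs}

Let $\Omega$ be $\delta$-flat at $(z,r)$, let $B=B(z,r)$, and let $U$ be $B$ or $\R^d$. The space $\dot H^1_0(\Omega\cap U)$ is the completion of $C_c^\infty(\Omega\cap U)$ for $\|\nabla u\|_{L^2}$. Its elements vanish on a fixed portion of $B$, so $\|u\|_{L^2(B)}\leq Cr\|\nabla u\|_{L^2(B)}$. For $f\in L^2(B)$, the solution $\cG_Uf\in\dot H^1_0(\Omega\cap U)$ of $Lu=f$ therefore exists and satisfies
\begin{equation}\label{energy}
\|\cG_Uf\|_{L^2(B)}+r\|\nabla\cG_Uf\|_{L^2}\leq Cr^2\|f\|_{L^2}.
\end{equation}
We write $\cG:=\cG_{\R^d}$.

If the coefficients are H\"older continuous and $x\in\Omega$, interior regularity shows that $f\mapsto\cG f(x)$ is bounded on $L^p$ of any ball, for $d<p<\infty$. Its kernel is $G(x,\cdot)$. The rows of $G(x,\cdot)$ are limits in distributions of functions $\cG^*f_k$, where $f_k$ approximates a Dirac mass at $x$. On a ball $B'$ at positive distance from $x$, these functions are bounded in $L^2(B')$ by duality. So the rows belong to $\cS^*(B')$, and the convergence is weak in $H^1_{loc}(B')$.

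\begin{defi}
Let $A\in\cA$. The \emph{pair} $(\Omega,A)$ is $\delta$-flat at $(z,r)$ if \eqref{flat} holds and, for $U=B$ or for $U=\R^d$,
\begin{equation}\label{pair}
\|\cG_Uf-\cG^0_Uf\|_{L^2(B)}\leq\delta r^2\|f\|_{L^2},\qquad f\in L^2(B).
\end{equation}
Here $\cG_U^0$ is the Green operator of some constant $\overline A\in\cA$ in $H_{z,r}\cap U$.
\end{defi}

This condition involves no periodicity, and it passes to the transposed operator.

\begin{lem}\label{lempair}
For every $\delta'>0$ there is $\delta>0$ such that, if $\Omega$ is $\delta$-flat at $(z,r)$, $A\in\Aper$ and $\varepsilon\leq\delta r$, then $(\Omega,A(\cdot/\varepsilon))$ is $\delta'$-flat at $(z,r)$.
\end{lem}

\begin{proof}
We may assume that $U=B=B(0,1)$ and $H_{z,r}=\R^d_+$. Consider sequences $\delta_k,\varepsilon_k\to0$, $\Omega_k$, $A_k$, and $f_k$ bounded in $L^2(B)$. Along a subsequence, $f_k\rightharpoonup f$ and $\overline{A_k}\to A^0$. Moreover $\cG_{B,k}f_k$ and $\cG^0_{B,k}f_k$ converge weakly in $H^1_0(B)$ and strongly in $L^2(B)$. Both limits vanish for $x_d<0$, so they lie in $H^1_0(B^+)$, where $B^+=B\cap\R^d_+$. Both solve $-\nabla\cdot A^0\nabla u=f$ in $B^+$. For the first one, test with $\varphi+\varepsilon_k\chi_k^*(\cdot/\varepsilon_k)\nabla\varphi$, $\varphi\in C_c^\infty(B^+)$, and use \eqref{twoscale}. The two limits thus coincide, which proves the lemma.
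\end{proof}

\begin{lem}[approximation]\label{lemapp}
Let $(\Omega,A)$ be $\delta$-flat at $(z,r)$.
\begin{enumerate}
\item[(i)] For $u\in\cS(B(z,r))$ there is $h\in\cS^0(B(z,r/2))$ with $\|u-h\|_{r/2}\leq C\delta\|u\|_r$.
\item[(ii)] There is an $N\times N$ matrix $W\in\cS(B(z,r/2))$ with $\|W-\ell_rI\|_{r/2}\leq C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Scale so that $r=1$, and put $B':=B(z,1/2)$.

(i) The space $\cS^0(B')$ is closed in $L^2(B')$. Let $h$ be the orthogonal projection of $u$ onto it, and let $g:=(u-h)1_{B'}$. If $f\in L^2(B\setminus B')$, then $\cG_U^0f\in\cS^0(B')$, so
\[
\int f\cdot\cG_U^{0*}g=\int g\cdot\cG_U^0f=0.
\]
Hence $\cG_U^{0*}g=0$ in $B\setminus B'$. By \eqref{pair}, $\varphi:=\cG_U^*g$ satisfies $\|\varphi\|_{L^2(B\setminus B')}\leq\delta\|g\|_{L^2}$. Take $\zeta\in C_c^\infty(B(z,7/8))$ equal to $1$ in $B(z,5/8)$. The equations for $\varphi$ and $u$ give
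\begin{align*}
\|g\|_{L^2}^2=\int g\cdot\zeta u&=\int A\nabla(\zeta u)\cdot\nabla\varphi-\int A\nabla u\cdot\nabla(\zeta\varphi)\\
&=\int A(u\otimes\nabla\zeta)\cdot\nabla\varphi-\int A\nabla u\cdot(\varphi\otimes\nabla\zeta).
\end{align*}
By Caccioppoli's inequality for $u$, and for $\varphi$ in the annulus, this is at most $C\delta\|u\|_{L^2(B)}\|g\|_{L^2}$.

(ii) For $\xi\in\R^N$, let $f:=-\nabla\cdot\overline A\nabla(\zeta\ell_1\xi)$ in $H_{z,1}$, and $f:=0$ elsewhere. Then $\cG^0_Uf=\zeta\ell_1\xi$, and $f=0$ in $B'$. Set $W\xi:=\cG_Uf$ and apply \eqref{pair}.
\end{proof}

\section{Boundary Harnack principle}\label{secbh}

For an $N\times N$ matrix $W\in\cS(B(z,r))$, define $M_{z,r}\xi:=m_{z,r}(W\xi)$. We call $W$ \emph{$\tau$-admissible at $(z,r)$} if $M_{z,r}$ is invertible and
\begin{equation}\label{adm}
e_{z,r}(W\xi)\leq\tau|M_{z,r}\xi|\qquad\text{for all }\xi.
\end{equation}
In that case we put $c_{z,r}=c_{z,r}(u):=M_{z,r}^{-1}m_{z,r}(u)$. The following theorem is the mean square form of the principle. It concerns a single center, and $A$ is only measurable.

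\begin{theo}\label{theo}
Let $0<\eta<1/4$. There are $\theta\in(0,1/4)$ and $C>0$, and for every $0<\tau\leq\theta/2$ there is $\delta>0$, such that the following holds. Let $(\Omega,A)$ be $\delta$-flat at $(z,\theta^jR)$ for $0\leq j\leq J$, and let $W$ be $\tau$-admissible at $(z,R)$. Then $W$ is $\tau$-admissible at all these radii. For any two of them $s\leq r$, and every $u\in\cS(B(z,R))$,
\begin{gather}
(r/R)^\eta|M_R\xi|\leq|M_r\xi|\leq(R/r)^\eta|M_R\xi|,\label{t1}\\
\|u-Wc_r\|_r\leq2(r/R)^{1-\eta}\|u\|_R,\label{t2}\\
|M_R(c_r-c_s)|\leq C(r/R)^{1-2\eta}\|u\|_R,\qquad|M_Rc_r|\leq C\|u\|_R.\label{t3}
\end{gather}
Moreover,
\begin{equation}\label{t4}
\tfrac12|M_rM_R^{-1}|\leq\sup_{0\neq u\in\cS(B(z,R))}\frac{\|u\|_r}{\|u\|_R}\leq C|M_rM_R^{-1}|.
\end{equation}
\end{theo}

The first two steps below prove Theorem \ref{theo}, and the third proves Result \ref{rA}.

\subsection*{First step}

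\begin{lem}[improvement lemma]\label{lemimp}
There is $C_0\geq1$ such that the following holds for $\theta\leq1/4$ and $\delta\leq\theta/10$. If $(\Omega,A)$ is $\delta$-flat at $(z,r)$ and at $(z,\theta r)$, and $u\in\cS(B(z,r))$, then
\begin{equation}\label{imp}
\begin{aligned}
e_{\theta r}(u)&\leq C_0\theta\,e_r(u)+C_\theta\delta\|u\|_r,\\
|m_{\theta r}(u)-m_r(u)|&\leq C_0\,e_r(u)+C_\theta\delta\|u\|_r.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Let $h$ be given by Lemma \ref{lemapp}, and let $m:=m_r(u)$. The function $h-\ell_rm$ belongs to $\cS^0(B(z,r/2))$, and $\|h-\ell_rm\|_{r/2}\leq CE$, where $E:=e_r(u)+\delta\|u\|_r$. By \eqref{model} there is $a$ with $|a|\leq CE$ and $\|h-\ell_r(m+a)\|_{\theta r}\leq C\theta E$. Replace $h$ by $u$, and use \eqref{tilt} to replace $\ell_r$ by $\ell_{\theta r}$. We get
\[
\|u-\ell_{\theta r}(m+a)\|_{\theta r}\leq C\theta\,e_r(u)+C_\theta\delta\|u\|_r.
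\]
The left side dominates both $e_{\theta r}(u)$ and $|m_{\theta r}(u)-m-a|$.
\end{proof}

\subsection*{Second step}

Define $\theta$ by $4C_0\theta^\eta=1$. Given $\tau\leq\theta/2$, take $\delta\leq\theta/10$ with $C_\theta\delta\leq\tau/8$. Note that $4C_0\theta=\theta^{1-\eta}\leq1$ and $C_0\tau\leq1/8$.

\begin{lem}[iteration lemma]\label{lemit}
Let $(\Omega,A)$ be $\delta$-flat at $(z,r)$ and at $(z,\theta r)$, and let $v\in\cS(B(z,r))$.
\begin{enumerate}
\item[(i)] If $e_r(v)\leq\tau|m_r(v)|$, then $|m_{\theta r}(v)-m_r(v)|\leq\frac14|m_r(v)|$ and $e_{\theta r}(v)\leq\tau|m_{\theta r}(v)|$.
\item[(ii)] In all cases $|m_{\theta r}(v)|\leq3C_0\|v\|_r$. If $W$ is $\tau$-admissible at $(z,\theta r)$, then
\[
\|v-Wc_{\theta r}(v)\|_{\theta r}\leq\theta^{1-\eta}\|v\|_r.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Here $\|v\|_r\leq2|m_r|$. By \eqref{imp},
\[
|m_{\theta r}-m_r|\leq(C_0\tau+\tau/4)|m_r|\leq\tfrac14|m_r|,\qquad e_{\theta r}\leq(\tau/4+\tau/4)|m_r|\leq\tau|m_{\theta r}|.
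\]
(ii) The first bound follows from \eqref{imp}. The functions $v$ and $Wc_{\theta r}(v)$ have the same slope at scale $\theta r$. The norm of their difference is thus at most
\[
e_{\theta r}(v)+\tau|m_{\theta r}(v)|\leq(C_0\theta+\tau/8+3C_0\tau)\|v\|_r\leq4C_0\theta\|v\|_r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo}]
Apply (i) to each $W\xi$. This propagates admissibility, and it gives \eqref{t1} because $\theta^\eta\leq1/4$. For $r=R$, we have $\|u-Wc_R\|_R\leq(1+\tau)\|u\|_R$. Now apply (ii) to $v=u-Wc_r$, for which $c_{\theta r}(v)=c_{\theta r}-c_r$. By induction we obtain \eqref{t2}, and also
\[
|M_{\theta r}(c_{\theta r}-c_r)|\leq6C_0(r/R)^{1-\eta}\|u\|_R.
\]
With \eqref{t1}, a geometric series gives the first part of \eqref{t3}. The second part follows since $|M_Rc_R|\leq\|u\|_R$. Finally,
\[
\|u\|_r\leq2|M_rc_r|+2(r/R)^{1-\eta}\|u\|_R,\qquad|M_rM_R^{-1}|\geq(r/R)^{\eta}\geq(r/R)^{1-\eta}.
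\]
This proves the upper bound in \eqref{t4}. The lower bound is obtained with $u=W\xi$.
\end{proof}

\subsection*{Third step: proof of Result \ref{rA}}

We return to periodic or constant coefficients, and take $\eta:=\min(\alpha,1-\alpha)/4$. Let $\mathcal R:=\{\theta^j:j\in\mathbb Z\}$. For $x\in\Omega$, let $z_x$ be a nearest boundary point, and let $r_x$ be the smallest element of $\mathcal R$ with $r_x\geq2D(x)$.

\begin{lem}\label{lempt}
Let $\tau$ and then $\delta$ be small enough. Assume the hypotheses of Theorem \ref{theo} at $z=z_x$, from $R\in\mathcal R$ down to $r=r_x$. Then
\begin{equation}\label{pt1}
C^{-1}r|M_r\xi|\leq|W(x)\xi|\leq Cr|M_r\xi|.
\end{equation}
For $u\in\cS(B(z,R))$, the quotient $q:=W^{-1}u$ satisfies
\begin{equation}\label{pt2}
|M_R(q(x)-c_r)|+r|M_R\nabla q(x)|\leq C(r/R)^{1-2\eta}\|u\|_R,\qquad|M_Rq(x)|\leq C\|u\|_R.
\end{equation}
\end{lem}

\begin{proof}
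Write $D=D(x)\in(\theta r/2,r/2]$. Since $B(x,D)\subset\Omega\cap B(z,r)$, flatness gives $D-\delta r\leq\ell_r(x)\leq D$. Let $V:=WM_r^{-1}$. By \eqref{adm}, $\|V\xi-\ell_r\xi\|_r\leq\tau|\xi|$. The interior Lipschitz estimate gives $|\nabla V|\leq C$ in $B(x,D/2)$, with $C$ independent of $\tau$. Averaging over the ball of center $x$ and radius $\tau^{2/(d+2)}D/2$, we find
\[
|V(x)-\ell_r(x)I|\leq C\tau^{2/(d+2)}r.
\]
Thus $|V(x)-DI|\leq D/2$ for small $\tau$ and $\delta$. This proves \eqref{pt1}, and also $|V^{-1}|+r|\nabla V^{-1}|\leq C/r$ at $x$. Next,
\[
q-c_r=M_r^{-1}V^{-1}v,\qquad v:=u-Wc_r,
\]
and the interior estimates give $|v|+r|\nabla v|\leq Cr\|v\|_r$ at $x$. Now \eqref{pt2} follows from \eqref{t1}, \eqref{t2} and \eqref{t3}.
\end{proof}

We fix such a $\tau$ from now on. By Lemma \ref{lempair}, the pair is as flat as we wish at $(z,r)$ for $z\in\partial\Omega\cap B(0,1)$ and $C_1\varepsilon<r\leq4$. We define $O$ by $D>2C_1\varepsilon$, and we may assume that it is not empty.

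Let $W$ be given by Lemma \ref{lemapp}(ii) at $(0,4)$. By \eqref{tilt}, $\|W-\ell_{z,1}I\|_{z,1}$ is small for all such $z$. So $W$ is admissible at $(z,1)$ and $|M_{z,1}-I|\leq1/2$. The bounds on $W(x)$ follow from \eqref{t1} and \eqref{pt1} with $R=1$.

Let $\|u\|_{L^2(B(0,2))}=1$. By \eqref{pt2}, $|q|\leq C$ and $|\nabla q|\leq CD^{-2\eta}$ in $\Omega\cap B(0,1/4)\cap\{D>C_1\varepsilon\}$. Take $x,y\in O$ and put $t:=|x-y|$. If $t\leq D(x)/2$, integration along the segment gives $|q(x)-q(y)|\leq Ct^{1-2\eta}$.

Otherwise $D(x),D(y)\leq3t$ and $|z_x-z_y|\leq6t$. Choose $s\in\mathcal R$ with $\theta^2s<6t\leq\theta s$. If $s>1$, the bound on $q$ suffices. If $s\leq1$, then $r_x,r_y\leq\theta s$, so \eqref{pt2} and \eqref{t3} give
\[
|q(x)-c_{z_x,s}|+|q(y)-c_{z_y,\theta s}|\leq Cs^{1-2\eta}.
\]
Put $c:=c_{z_x,s}-c_{z_y,\theta s}$. Since $B(z_y,\theta s)\subset B(z_x,s)$, \eqref{t1} and \eqref{t2} yield
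\[
s^\eta|c|\leq C\|Wc\|_{z_y,\theta s}\leq C\|u-Wc_{z_x,s}\|_{z_x,s}+C\|u-Wc_{z_y,\theta s}\|_{z_y,\theta s}\leq Cs^{1-\eta}.
\]
Again $|q(x)-q(y)|\leq Ct^{1-2\eta}$. As $1-2\eta\geq\alpha$, Result \ref{rA} is proved.\qed

\section{Entire solutions and Green's kernel}\label{secentire}

\begin{prop}\label{propentire}
Let $Z\subset\R^d$ be nonempty. Let $(\Omega,A)$ be $\delta$-flat at $(z,r)$ for all $z\in Z$ and $r>r_0\geq0$, with $\delta$ small. There is $W\in\cS(\R^d)$ which is admissible at all these $(z,r)$ with $r\in\mathcal R$. If $u\in\cS(\R^d)$ and $\|u\|_{z,R}=o(R^{1-\eta})$ as $R\to\infty$, then $u=Wc$ for a constant $c$.
\end{prop}

\begin{proof}
Fix $z_0\in Z$ and $r_1\in\mathcal R$ with $r_1>r_0$. For large $R\in\mathcal R$, let $W_R$ be given by Lemma \ref{lemapp}(ii) at $(z_0,4R)$. By \eqref{tilt} it is admissible at $(z,R)$ for $z\in Z\cap B(z_0,R)$. By Theorem \ref{theo} it stays admissible at the smaller radii above $r_0$.

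Multiply $W_R$ on the right by a constant matrix so that $M_{z_0,r_1}=I$. This preserves admissibility. By \eqref{t1}, $\|W_R\xi\|_{z_0,r}\leq2(r/r_1)^\eta|\xi|$ for $r\in\mathcal R\cap[r_1,R]$. By Caccioppoli's inequality, a subsequence converges in $L^2_{loc}$ to some $W\in\cS(\R^d)$. The limit satisfies \eqref{adm} at every $(z,r)$ under consideration, and $M_{z_0,r_1}=I$. Suppose that $M_{z,r}\xi=0$. Lemma \ref{lemit}(i) gives $M_{z,s}\xi=0$ for all larger $s\in\mathcal R$, hence $W\xi\equiv0$ and $\xi=0$. So $W$ is admissible.

Finally, let $R\to\infty$ in \eqref{t2}. We get $u=Wc_r$ in $B(z,r)$ for every $r$, and $c_r$ does not depend on $r$ because $M_r$ is invertible.
\end{proof}

\begin{proof}[Proof of Result \ref{rB}]
The first assertion follows from Lemma \ref{lempair}, Proposition \ref{propentire} with $Z=\partial\Omega$, and \eqref{pt1}, since $\eta\leq\alpha<1-\eta$.

Choose $r\in\mathcal R$ with $\theta\rho/8<r\leq\rho/8$. Then $r\geq r_x,r_y$, and the balls $B(z_x,r)$ and $B(z_y,r)$ have disjoint closures. Put $M:=M_{z_x,r}$ and $M^*:=M^*_{z_y,r}$. For bounded $f$ supported in $B(z_y,r)$, \eqref{pt2} and \eqref{energy} give
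\[
|MW(x)^{-1}\cG f(x)|\leq C\|\cG f\|_{z_x,r}\leq Cr^{1-d/2}\|f\|_{L^2}.
\]
By duality, $T:=MW(x)^{-1}G(x,\cdot)$ satisfies $\|T\|_{z_y,r}\leq Cr^{-d}$. Its rows belong to $\cS^*(B(z_y,r))$. A second use of \eqref{pt2} gives $|M^*W^*(y)^{-1}T(y)^T|\leq Cr^{-d}$.

Lastly, $r_p$ is comparable to $r$, and $B(z_p,r_p)\subset B(z_x,s)$ for some $s\in\mathcal R$ with $r\leq s\leq Cr$. By \eqref{pt1} and \eqref{t1},
\[
|W(p)\xi|\leq Cr\|W\xi\|_{z_x,s}\leq Cr|M\xi|.
\]
So $|W(p)M^{-1}|\leq Cr$, and likewise $|W^*(p)(M^*)^{-1}|\leq Cr$. This proves \eqref{factor}.
\end{proof}

\section{Asymptotics of Green and Poisson kernels}\label{secexp}

In this section and the next, $\Omega$ is a bumpy half-space and $L=-\nabla\cdot A\nabla$ with $A\in\Aper$. All centers lie on $\partial\R^d_+$, and $\ell=x_d^+$. The class $\cS^0$ and the operator $\cG^0$ refer to the homogenized matrix in $\R^d_+$.

\subsection{Large scale estimates}

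The next lemma uses the duality argument known from smooth domains \cite{Sus}.

\begin{lem}\label{lemrate}
For $B=B(z,r)$, $r\geq1$ and $f\in L^2(B)$, we have $\|\cG f-\cG^0f\|_{L^2(B)}\leq Cr\|f\|_{L^2}$. In particular $(\Omega,A)$ is $(C/r)$-flat at $(z,r)$ for large $r$.
\end{lem}

\begin{proof}
Let $\|f\|_{L^2}=1$, $u:=\cG f$ and $\bar u:=\cG^0f$. In $\R^d_+$ we have $\|\nabla\bar u\|_{L^2}\leq Cr$ and $\|\nabla^2\bar u\|_{L^2}\leq C$. Hence $\int|\nabla\bar u(x',t)|^2dx'\leq Cr$ for $t>0$. On the strip $\Sigma:=\{0<x_d<3\}$ this gives $\|\bar u\|_{H^1(\Sigma)}\leq Cr^{1/2}$.

Let $\zeta(x_d)$ be smooth, equal to $0$ for $x_d\leq2$ and to $1$ for $x_d\geq3$. Put
\[
\tilde u:=\zeta\bar u+\chi\nabla(\zeta\bar u)\in\dot H^1_0(\Omega).
\]
For $\varphi\in\dot H^1_0(\Omega)\subset\dot H^1_0(\R^d_+)$, we have $\int A\nabla u\cdot\nabla\varphi=\int\overline A\nabla\bar u\cdot\nabla\varphi$. So \eqref{twoscale} gives
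\begin{equation}\label{resid}
\begin{aligned}
\Bigl|\int A\nabla(u-\tilde u)\cdot\nabla\varphi\Bigr|&=\Bigl|\int\bigl[\overline A\nabla((1-\zeta)\bar u)-\Xi\nabla^2(\zeta\bar u)\bigr]\cdot\nabla\varphi\Bigr|\\
&\leq C\|\nabla\varphi\|_{L^2}+Cr^{1/2}\|\nabla\varphi\|_{L^2(\Sigma)}.
\end{aligned}
\end{equation}
With $\varphi=u-\tilde u$ we get $\|\nabla(u-\tilde u)\|_{L^2}\leq Cr^{1/2}$, and therefore $\|\nabla u\|_{L^2(\Sigma)}\leq Cr^{1/2}$.

The last bound holds for $L^*$ as well. If $\|g\|_{L^2(B)}=1$, then $\varphi:=\cG^*g$ thus satisfies $\|\nabla\varphi\|_{L^2(\Sigma)}\leq Cr^{1/2}$, besides $\|\nabla\varphi\|_{L^2}\leq Cr$. Inserting it in \eqref{resid} yields $\|u-\tilde u\|_{L^2(B)}\leq Cr$. We conclude because $\|\tilde u-\bar u\|_{L^2}\leq Cr$.
\end{proof}

Estimate \eqref{lip} below is the large scale Lipschitz estimate of \cite{KP1,KP2,Zhu}. We include its short proof.

\begin{prop}\label{propW}
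For $1\leq r\leq R$ and $u\in\cS(B(z,R))$,
\begin{equation}\label{lip}
\|u\|_{z,r}\leq C\|u\|_{z,R}.
\end{equation}
There is a unique $W\in\cS(\R^d)$ such that
\begin{equation}\label{Wb}
\|W-\ell I\|_{z,r}\leq C/r\qquad\text{for all }z\in\partial\R^d_+,\ r\geq1.
\end{equation}
\end{prop}

\begin{proof}
It is enough to consider radii in a geometric sequence and larger than a fixed constant. By Lemma \ref{lemrate}, \eqref{imp} holds with $\delta=C/r$. The quantity $Q_r:=|m_r|+2C_0e_r$, which is comparable to $\|u\|_r$, then satisfies $Q_{\theta r}\leq(1+C/r)Q_r$. This gives \eqref{lip}, and \eqref{lip} implies uniqueness.

Take $W$ from Proposition \ref{propentire} with $Z=\partial\R^d_+$, and let $u=W\xi$. We have
\[
e_r\leq\tfrac14e_{r/\theta}+Cr^{-1}|m_{r/\theta}|,\qquad|m_{r/\theta}|\leq\tfrac43|m_r|,\qquad e_r\leq\tau|m_r|.
\]
Iterating towards large radii gives $e_r\leq Cr^{-1}|m_r|$. By \eqref{imp}, $|m_{r/\theta}-m_r|\leq Cr^{-1}|m_r|$. Hence $M_{z,r}$ has an invertible limit $M_z$, and
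\[
\|W\xi-\ell M_z\xi\|_{z,r}\leq Cr^{-1}|M_z\xi|.
\]
In particular $r^{-1}W(r\,\cdot)\to\ell M_z$ in $L^2_{loc}$, so $M_z$ does not depend on $z$. Replace $W$ by $WM_z^{-1}$.
\end{proof}

\subsection{Asymptotic expansion}

\begin{lem}\label{lemexp}
Let $u\in\cS(B(z,R))$ and $\bar u\in\cS^0(B(z,R))$, with $\|\bar u\|_R\leq1$ and $\|u-\bar u\|_R\leq1/R$. Put $a:=\partial_d\bar u(z)$. Then
\[
\|u-\bar u-(W-\ell I)a\|_r\leq C\,\frac{\log(2R/r)}R,\qquad1\leq r\leq R.
\]
\end{lem}

\begin{proof}
Let $w:=\bar u-\ell a$, so that $\|w\|_r\leq Cr/R$ by \eqref{model}. Let $r_j:=\sigma^jR$, with $\sigma\leq1/2$ to be chosen. We construct vectors $b_j$, starting from $b_0=a$, and set $F_j:=\|u-Wb_j-w\|_{r_j}$. By \eqref{Wb}, $F_0\leq C/R$.

If $r_j$ is large, Lemmas \ref{lemapp} and \ref{lemrate} provide $h\in\cS^0(B(z,r_j/2))$ with
\[
\|u-Wb_j-h\|_{r_j/2}\leq CE_j,\qquad E_j:=F_j/r_j+1/R.
\]
Thus $\|h-w\|_{r_j/2}\leq C(F_j+E_j)$. Let $b:=\partial_d(h-w)(z)$ and $b_{j+1}:=b_j+b$. Then $|b|\leq C(F_j+E_j)$, and
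\[
u-Wb_{j+1}-w=(u-Wb_j-h)+(h-w-\ell b)+(\ell I-W)b.
\]
Using \eqref{model} for the second term and \eqref{Wb} for the third, we obtain
\[
F_{j+1}\leq(C\sigma+C_\sigma/r_j)F_j+C_\sigma/R.
\]
Fix $\sigma$ with $C\sigma\leq1/4$. As long as $r_j$ exceeds a fixed constant, it follows that $F_j\leq C/R$ and $|b_j-a|\leq Cj/R$. Since $\|W\|_r\leq C$, we get $\|u-Wa-w\|_{r_j}\leq C(j+1)/R$. This is the claim for $r=r_j$. Every $r\in[1,R]$ lies in $[r_j/C,r_j]$ for one of these $j$.
\end{proof}

\begin{proof}[Proof of Result \ref{rC}]
Let $\rho:=|x-z|$ and $R:=\rho/4$. Take a bounded $f$ supported in $B(z,R)$, with $\|f\|_{L^2}=\rho^{d/2-1}$. Put $u:=\cG f$ and $\bar u:=\cG^0f$. By Lemma \ref{lemrate} and \eqref{energy},
\begin{equation}\label{avg}
\fint_{B(z,2\rho)}|u-\bar u|^2\leq C,\qquad\fint_{B(z,2\rho)}|\bar u|^2\leq C\rho^2.
\end{equation}
Since $f=0$ in $B(x,3\rho/4)$, we have $\rho^{-1}|\bar u|+|\nabla\bar u|+\rho|\nabla^2\bar u|\leq C$ in $B(x,\rho/2)\cap\R^d_+$.

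Let $t:=\min(x_d/2,\rho/32)$, so that $B(x,t)\subset\Omega$. We claim that $\fint_{B(x,t)}|u-\bar u|^2\leq C$. If $x_d\geq\rho/16$, this follows from \eqref{avg}. Otherwise apply Lemma \ref{lemexp} at the center $(x',0)$, with radii $R$ and $r=2x_d$. Together with \eqref{Wb} it gives $\|u-\bar u\|_r\leq C/r$, which implies the claim.

By \eqref{twoscale}, $L(u-\bar u-\chi\nabla\bar u)=\nabla\cdot(\Xi\nabla^2\bar u)$ in $B(x,t)$. So \eqref{AL} gives $|u(x)-\bar u(x)|\leq C$. Also $|\bar u(x)|\leq C\rho$. Since $f$ is arbitrary, duality yields
\[
\|G(x,\cdot)-G^0(x,\cdot)\|_{z,R}\leq C\rho^{-d},\qquad\|G^0(x,\cdot)\|_{z,R}\leq C\rho^{1-d}.
\]
Apply Lemma \ref{lemexp} for $L^*$ to the rows of these kernels, with $r=8$. By \eqref{model}, we also have $\|G^0(x,\cdot)-\ell K(x,z)\|_{z,8}\leq C\rho^{-d}$. Therefore
\[
\|G(x,\cdot)-K(x,z)(W^*)^T\|_{z,8}\leq C\rho^{-d}\log\rho.
\]
The rows of this difference are in $\cS^*(B(z,8))$, and Caccioppoli's inequality gives the estimate. Its sharpness is shown in Remark \ref{remsharp}.
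\end{proof}

\begin{rem}[Poisson's kernel]
Let $\partial\Omega$ be the graph of $\psi$, with $\|\nabla\psi\|_{C^{0,\nu_0}}\leq M_0$ and outer normal $\nu$. Poisson's kernel is $P_{ij}(x,y)=-A^{\alpha\beta}_{kj}\,\partial_{y_\alpha}G_{ik}\,\nu_\beta$. Define $\omega_{ij}:=-A^{\alpha\beta}_{kj}\,\partial_\alpha W^*_{ki}\,\nu_\beta$. Schauder estimates at unit scale show that $\omega$ is bounded. They also turn Result \ref{rC}, with $z=(y',0)$, into
\begin{equation}\label{poisson}
|P(x,y)-K(x,z)\,\omega(y)|\leq C\,\frac{\log|x-y|}{|x-y|^d},\qquad y\in\partial\Omega.
\end{equation}
\end{rem}

\begin{rem}[sharpness]\label{remsharp}
Let $d=2$ and $L=-\Delta$. The map $F(\zeta):=\zeta+\frac14\log(\zeta+i)$ satisfies $|F'-1|\leq1/4$ in the upper half-plane. It sends that half-plane conformally onto the region above a smooth graph with $0<\psi<\pi/4$. Here $W=\operatorname{Im}F^{-1}$ and $K(x,0)=x_2/(\pi|x|^2)$. At $y=F(0)=i\pi/8$, conformal invariance gives $P(x,y)=K(F^{-1}(x),0)\,\omega(y)$, with $\omega(y)=1/|F'(0)|$. For $x=(R,R)$ we have $F^{-1}(x)=(R-\frac14\log R,R)+O(1)$. Hence
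\[
P(x,y)-K(x,0)\,\omega(y)=\omega(y)\,\frac{\log R}{8\pi R^2}+O(R^{-2}).
\]
\end{rem}

\section{Boundary layer tails}\label{secbl}

We prove Result \ref{rD}, with $\|g\|_{ul}=1$. Fix $\vartheta(x)=\vartheta_1(x')\vartheta_2(x_d)\in C_c^\infty(B(0,4))$, with $\int\vartheta_1=1$ and $\vartheta_2=1$ on $[-1,2]$. For $z\in\partial\R^d_+$ put $g_z:=\vartheta(\cdot-z)g$. The effective datum $\bar g$ is defined by
\begin{equation}\label{gbar}
\bigl(\overline A^{dd}\bar g(z)\bigr)_i:=-\int_\Omega A\nabla g_z\cdot\nabla W^*_i,
\end{equation}
where $W_i^*$ is the $i$-th column of $W^*$. It is bounded, by \eqref{Wb} and Caccioppoli's inequality.

\subsection{Existence and expansion}

The difference of two solutions lies in $\cS(\R^d)$, and its norm $\|\cdot\|_{z,R}$ is $O(1/R)$. It vanishes by \eqref{lip}.

For existence, let $u_z\in\dot H^1_0(\Omega)$ solve $L(u_z+g_z)=0$ in $\Omega$. Then $\|\nabla u_z\|_{L^2}\leq C$. Take $w\in\partial\R^d_+$ with $\rho:=|w-z|\geq32$, and $f\in L^2(B(w,\rho/4))$. By \eqref{lip} for $L^*$ and \eqref{energy},
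\[
\Bigl|\int f\cdot u_z\Bigr|=\Bigl|\int A\nabla g_z\cdot\nabla\cG^*f\Bigr|\leq C\|\cG^*f\|_{z,8}\leq C\|\cG^*f\|_{z,\rho/4}\leq C\rho^{1-d/2}\|f\|_{L^2}.
\]
So $\|u_z\|_{w,\rho/4}\leq C\rho^{-d}$. Using \eqref{lip} once more, and the energy bound when $w$ is near $z$, we get for each fixed $r$
\[
\|u_z\|_{H^1(B(w,r))}\leq C_r(1+|w-z|)^{-d}.
\]
Thus $v:=\int(g_z+u_z)\,dz$ converges in $H^1_{loc}$, with uniform bounds on the unit balls in $\{|x_d|<40\}$. It solves $Lv=0$ in $\Omega$, with boundary values $\vartheta_2g=g$.

Let $x_d\geq32$. Letting $f$ approach a Dirac mass at $x$ in the identity $\int f\cdot u_z=-\int A\nabla g_z\cdot\nabla\cG^*f$, we find
\[
(u_z(x))_i=-\int A\nabla g_z\cdot\nabla G_i(x,\cdot),
\]
where $G_i$ is the $i$-th row of $G$. Result \ref{rC} gives
\[
|u_z(x)-P^0(x,z)\bar g(z)|\leq C|x-z|^{-d}\log|x-z|.
\]
Integration in $z$ proves \eqref{blexp}.

Recall from \cite{ADN,DMMM} that $P^0(x,z)=x_d^{1-d}p((x'-z')/x_d)$, where $p$ is integrable and $\int p=I$. So $v$ is bounded for $x_d\geq32$. By Caccioppoli's inequality, it is a solution in the required sense.

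\subsection{The convergence criterion}

Let $v^0$ be the Poisson integral of $\bar g$. By \eqref{blexp}, $v$ has the tail $V$ exactly when $v^0$ does. We have
\[
v^0(Rx)=\int P^0(x,z)\,\bar g(Rz)\,dz.
\]
The kernels $P^0((x',1),\cdot)$ with $|x'|\leq\kappa$ form a compact subset of $L^1$. Hence weak-$*$ convergence of $\bar g(R\,\cdot)$ to $V$ implies that the tail is $V$. Conversely, suppose that the tail is $V$. Every weak-$*$ limit point of $\bar g(R\,\cdot)$ then has Poisson integral identically equal to $V$. Letting $x_d\to0$, we see that it equals $V$.

\subsection{Almost periodic and random walls}

Let $\mathbb T$ be the quotient of $\R^d$ by the lattice of periods, and give $X:=C(\R^{d-1};[0,1])$ the topology of locally uniform convergence. For $(\psi,y)\in X\times\mathbb T$, let $\Phi(\psi,y)$ be the value $\bar g(0)$ for the data $\psi$, $A(y+\cdot)$ and $g(y+\cdot)$. Since $W^*$ is unique,
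\[
\bar g(z)=\Phi(\psi(z'+\cdot),z).
\]

The bounded function $\Phi$ is continuous. To see this, let $(\psi_k,y_k)\to(\psi,y)$. The corresponding matrices $W^*_k$ are bounded in $H^1_{loc}$. Any weak limit solves the limiting equation above the graph of $\psi$, vanishes almost everywhere below it, and satisfies \eqref{Wb}. Its localizations lie in $H^1_0(\Omega)$, because they are limits of their upward translates. By uniqueness it is $W^*$. The other factor in \eqref{gbar} converges strongly in $L^2$, so $\Phi(\psi_k,y_k)\to\Phi(\psi,y)$.

If $\psi$ is almost periodic, then $z\mapsto(\psi(z'+\cdot),z)$ is almost periodic and its range has compact closure. Hence $\bar g$ is almost periodic. It has a mean value, and the criterion applies.

Now let $\psi$ be stationary, and let $y$ be independent and uniform on $\mathbb T$. The ergodic theorem \cite[Theorem 7.2]{JKO} states that almost every realization of a bounded stationary field has a mean value, in the weak-$*$ sense above. By Fubini's theorem, for almost every $\psi$, the function $z\mapsto\Phi(\psi(z'+\cdot),y+z)$ has a mean $V(\psi,y)$ for almost every $y$. We need the particular value $y=0$. Put
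\[
\varrho_k(\psi):=\sup_{|y-\tilde y|\leq1/k}|\Phi(\psi,y)-\Phi(\psi,\tilde y)|.
\]
These bounded functions decrease to $0$. The mean values of $z\mapsto\varrho_k(\psi(z'+\cdot))$ decrease with $k$ and have expectation $\mathbb E\varrho_k$, so they tend to $0$ almost surely. It follows that, almost surely, $V(\psi,y)$ exists for every $y$ and is continuous in $y$. In particular the tail $V(\psi,0)$ exists.

If $\psi$ is weakly mixing, the invariant functions on $X\times\mathbb T$ depend only on $y$. This applies to $V$, and by continuity $V(\psi,0)$ is almost surely constant. Result \ref{rD} is proved.\qed

\section{Further generalizations}\label{secgen}

The second step of section \ref{secbh} uses only \eqref{imp} and the orthogonal decomposition into slope and excess. We verify these in two other settings.

\subsection{The Stokes system}

Here $u\in\cS(U)$ means that $u$ is divergence free, vanishes on $\partial\Omega$ as before, and satisfies $\int\nabla u\cdot\nabla\varphi=0$ for all divergence free $\varphi\in H^1_0(\Omega)$ compactly supported in $U$. We assume that there is $K_0\geq1$ such that, for every ball $B$ and every $f\in L^2(\Omega\cap B)$ of mean zero,
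\begin{equation}\label{bog}
\nabla\cdot w=f\quad\text{for some }w\in H^1_0(\Omega\cap K_0B)\text{ with }\|\nabla w\|_{L^2}\leq K_0\|f\|_{L^2}.
\end{equation}
By \cite{ADM}, this holds if $\Omega\cap B$ always lies in a John subdomain of $\Omega\cap K_0B$ with a uniform John constant. The slope $m_{z,r}$ is now the projection onto $n_{z,r}^\perp$ of the former slope. The matrix $W$ has $d-1$ columns, and $M_{z,r}$ maps $\R^{d-1}$ to $n_{z,r}^\perp$.

\begin{theo}
Under \eqref{bog}, Theorem \ref{theo} holds for the Stokes system, with flatness of $\Omega$ in place of flatness of the pair, and with $\delta$ depending also on $K_0$. An admissible $W$ exists at every $(z,R)$ where $\Omega$ is $\delta$-flat.
\end{theo}

\begin{proof}
Let $B(x,2K_0s)\Subset U$, and let $\zeta$ be a cut-off between $B(x,s)$ and $B(x,2s)$. Test the equation with $\zeta^2u-w$, where $w$ is given by \eqref{bog} for $f=u\cdot\nabla\zeta^2$. We get
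\[
\|\nabla u\|^2_{L^2(B(x,s))}\leq Cs^{-1}\|u\|_{L^2(B(x,2s))}\|\nabla u\|_{L^2(B(x,2K_0s))}.
\]
Young's inequality and the standard absorption lemma \cite{GiMo,Sim} turn this into Caccioppoli's inequality.

By Rellich's theorem, as $\delta\to0$, normalized solutions converge along subsequences in $L^2(B(z,r/2))$ to Stokes flows in a half-ball that vanish on its flat side. This is Lemma \ref{lemapp}(i), with $o(1)$ in place of $C\delta$. Estimate \eqref{model} holds for such flows \cite{GiMo}, and $a\cdot n=0$ because the divergence vanishes. In view of \eqref{tilt}, the proof of Lemma \ref{lemimp} gives \eqref{imp} with $o(1)$ in place of $\delta$. This is all that the second step needs.

For existence, let $B=B(z,R)$ and $\xi\perp n$. The field $g:=((x-z)\cdot n-2\delta R)^+\xi$ is divergence free. Let $W\xi:=g+w$ minimize the Dirichlet integral in $B$ among divergence free $w\in H^1_0(\Omega\cap B)$. Since $\int\nabla w=0$,
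\[
\|\nabla w\|_{L^2}^2=\int_{\Omega\cap B}(\xi\otimes n-\nabla g)\cdot\nabla w\leq C(\delta R^d)^{1/2}|\xi|\,\|\nabla w\|_{L^2}.
\]
Hence $\|W\xi-\ell_R\xi\|_R\leq C\delta^{1/2}|\xi|$, and $W$ is admissible.
\end{proof}

\subsection{Complex coefficients in Lipschitz domains}

Flatness of the boundary can be traded for closeness to a real scalar equation. For $N=2$, the next theorem covers measurable complex coefficients close to real symmetric ones.

\begin{theo}
Let $\Omega$ lie above a graph of Lipschitz constant $M_0$, with $0\in\partial\Omega$. There are $\alpha,\delta,C>0$ with the following property. Let $A\in\cA$ satisfy $\|A-a\otimes I_N\|_{L^\infty}\leq\delta$, where $a\in\cA$ is scalar and symmetric. Then there is $W\in\cS(B(0,2))$, invertible in $\Omega\cap B(0,1/4)$, with $\|W\|_{L^2}\leq C$ and
\[
\|W^{-1}u\|_{C^{0,\alpha}(\Omega\cap B(0,1/4))}\leq C\|u\|_{L^2(B(0,2))},\qquad u\in\cS(B(0,2)).
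\]
\end{theo}

\begin{proof}
Let $\ell$ be a positive solution for $a$ in the intersection of $\Omega$ with a large ball, vanishing on $\partial\Omega$, with $\|\ell\|_{L^2(B(0,2))}=1$. Use $\ell$ in place of every $\ell_{z,r}$, with the norm $\|u\|_{z,r}:=\|u\|_{L^2(B(z,r))}/\|\ell\|_{L^2(B(z,r))}$. Slope and excess are again defined by orthogonal projection.

We use two facts from the scalar theory \cite{CFMS,JK}. First, by the Harnack and Carleson inequalities, $\ell(x)^2$ is comparable to $\fint_{B(z,r)}\ell^2$ whenever $D(x)$ and $|x-z|$ are comparable to $r$. So the norms on comparable nested balls are related as before. Second, the quotient by $\ell$ of a solution for $a$ vanishing on the boundary is H\"older continuous of some order $\gamma\in(0,1)$. This gives \eqref{model} with $(s/r)^\gamma$ in place of $s/r$.

Let $h$ solve the equation for $a$ in $\Omega\cap B(z,r/2)$, with the boundary values of $u$. The energy estimate and Caccioppoli's inequality give $\|u-h\|_{r/2}\leq C\delta\|u\|_r$. Thus \eqref{imp} holds with $C_0\theta^\gamma$ in place of $C_0\theta$. Taking $\eta<\gamma/4$ and $\tau\leq\theta^\gamma/2$, the second step gives Theorem \ref{theo} with exponents $\gamma-\eta$ and $\gamma-2\eta$.

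Let $W$ solve $LW=0$ in $\Omega\cap B(0,2)$, with boundary values $\ell I$. Then $\|W-\ell I\|_{L^2}\leq C\delta$, so $W$ is admissible at $(z,1)$ for $z\in\partial\Omega\cap B(0,1)$. For small $\delta$, solutions of $L$ satisfy scale invariant interior $C^{0,\sigma}$ estimates for some $\sigma>0$ \cite{Aus,HK}. Use these instead of the Lipschitz estimate in Lemma \ref{lempt}. For small $\tau$ they give $|WM_r^{-1}-\ell I|\leq\ell/2$ in $B(x,D(x)/2)$, and then
\[
|q(x)-c_r|+r^\sigma[q]_{C^{0,\sigma}(B(x,D(x)/2))}\leq Cr^{\gamma-2\eta}\|u\|_{L^2(B(0,2))}.
\]
The end of the third step now applies, with $\alpha=\min(\sigma,\gamma-2\eta)$.
\end{proof}

\subsection{Failure in a wedge}\label{seccounter}

Let $\Omega=\{x_1>0,\ x_2>0\}\subset\R^3$. For small $t\neq0$, the system
\begin{equation}\label{counter}
\Delta u_1=0,\qquad\bigl(\Delta-\tfrac32\partial_1\partial_2\bigr)u_2=t\,\partial_3(\partial_1-\partial_2)u_1
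\end{equation}
has constant coefficients in $\cA$, for a suitable $\lambda$.

\begin{prop}
For \eqref{counter}, there is no $W\in\cS(B(0,r))$, invertible in $\Omega$ near $0$, such that $W^{-1}u$ has a limit at $0$ for every $u\in\cS(\R^3)$.
\end{prop}

\begin{proof}
Direct computation shows that the columns of
\[
U:=1_\Omega\begin{pmatrix}x_1x_2&x_1x_2x_3\\0&\frac t5x_1x_2(x_1-x_2)\end{pmatrix}
\]
belong to $\cS(\R^3)$. Let $u\in\cS(B(0,r))$ and $s:=|(x_1,x_2)|$. By odd reflection, $u_1$ is $x_1x_2$ times a smooth function. Near $0$ we thus have $u_1=O(s^2)$, and the right side of the second equation is $O(s)$.

A linear change of $(x_1,x_2)$ turns the second operator into the Laplacian, and $\Omega$ into a wedge $\{|\phi|<\beta/2\}$ with $\beta=\arccos(3/4)<\pi/4$. In the new polar coordinates, $-\Delta(s^3\cos4\phi)=7s\cos4\phi\geq cs$. In a small ball, split $u_2$ into the solution with zero boundary values and a harmonic function. The first part is $O(s^3)$ by the maximum principle. The second is $O(s^{\pi/\beta})$ by the scalar boundary Harnack principle. So $u_2=O(s^3)$.

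Consequently $\det W=O(s^5)$ for every $W\in\cS(B(0,r))$. But $\det U=\frac t5x_1^2x_2^2(x_1-x_2)$. Hence $\det(W^{-1}U)$ vanishes on $\{x_1=x_2\}$ and stays away from zero on $\{x_1=2x_2\}$. It has no limit at $0$.
\end{proof}

\end{document}
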